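\documentclass[reqno]{amsart}
\usepackage{amssymb,amsthm,amsmath,enumerate,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}
\newcommand{\mc}[1]{{\mathcal #1}}
\newcommand{\mf}[1]{{\mathfrak #1}}
\newcommand{\bb}[1]{{\mathbb #1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\<}{\langle}
\renewcommand{\>}{\rangle}
\newcommand{\la}{\langle\!\langle}
\newcommand{\ra}{\rangle\!\rangle}
\newcommand{\p}{\partial}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Cov}{\operatorname{Cov}}
\allowdisplaybreaks

\begin{document}

\title[Maximal Current for the ASEP with a Slow Membrane]{Maximal Current for the ASEP\\ with a Slow Membrane in Dimension $d\geq 3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

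\begin{abstract}
We study the asymmetric simple exclusion process (ASEP) on $\bb Z^d$, $d\geq3$, with drift $m>0$ along the first coordinate and with a slow membrane. The membrane is a hyperplane orthogonal to the drift, and the rates of the bonds crossing it are multiplied by $1-\eps$. Without the membrane, the largest stationary current is $m/4$. We prove that with the membrane it equals $m/4-m^3\eps^2/(64D^2)+O(\eps^{2+c})$, where $c>0$ and $D$ is the Green--Kubo diffusion coefficient at density one half. Hence an arbitrarily weak membrane creates a macroscopic jam, which answers the slow bond question of Janowsky and Lebowitz in every dimension $d\geq3$. The transition is of second order, whereas for the one-dimensional totally asymmetric process it is known to be of infinite order.
\end{abstract}

\maketitle

\section{Introduction}\label{s1}

Which microscopic details of a large system remain visible at the macroscopic scale? Exclusion processes with a localized defect are among the simplest models in Statistical Mechanics where this question can be posed precisely. We refer to \cite{kl,li} for the general theory.

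For symmetric rates, a defect must be very strong in order to be seen. This was shown in \cite{fgn} for a slow bond in dimension one, and by Franco and Tavares \cite{ft} for a slow membrane in any dimension. If the bonds crossing a surface have rate $\alpha n^{-\beta}$, where $n$ is the scaling parameter, a boundary condition appears in the hydrodynamic limit only for $\beta\geq1$. In particular, slowing the bonds by a constant factor has no macroscopic effect.

When the particles are driven through the defect, a constant factor may already limit the current and cause a jam. Janowsky and Lebowitz \cite{jl1,jl2} asked whether this happens for an \textit{arbitrarily weak} slowdown. This is the \textit{slow bond problem}; see \cite{clst} for its history. The hydrodynamic limits of \cite{se,ba} contain the maximal current through the defect as an undetermined constant. For the totally asymmetric process on $\bb Z$, the answer was shown to be positive in \cite{bss}, and in \cite{ssz} the loss of current was shown to be smaller than any power of the slowdown. Both proofs rely on last passage percolation.

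In dimension $d\geq2$ the slow bond becomes a slow membrane, a model simulated in \cite{acjl} for $d=2$. Here there is no height function and no last passage representation. To the best of our knowledge, the literature does not decide whether a weak membrane lowers the maximal current.

In the present paper we settle this question in every dimension $d\geq3$ and compute the loss. If the drift is $m$ and the rates across the membrane are multiplied by $1-\eps$, the maximal current is
\begin{equation}\label{intro}
\frac m4-\frac{m^3}{64D^2}\,\eps^2+O(\eps^{2+c})\,,
\end{equation}
where $D$ is the bulk diffusion coefficient in the direction of the drift.

Formula \eqref{intro} can be interpreted through \textit{Fick's Law}. Near density $1/2$, the membrane removes an amount $\eps m/4$ of driven current, and a diffusive current must make up for it. This suggests the transmission condition
\begin{equation*}
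D\,\big(\rho(0^-)-\rho(0^+)\big)\;=\;\eps m/4\,,
\end{equation*}
which takes the place of the Robin condition of \cite{ft}. The bulk current $m\rho(1-\rho)$ is the same on both sides, so $\rho(0^\mp)=1/2\pm\eps m/(8D)$, and \eqref{intro} follows. The mean field approximation of \cite{jl2} gives this formula with the bare diffusion coefficient. The true coefficient $D$ also contains the time integral of the current correlations.

The main obstacle in the proof is that the membrane is sharp. Relative to a product measure, it produces entropy at a rate of order $\eps^2$ per unit area, while the jam to be detected corresponds to a rate of order $\eps^3$. We overcome this in two steps. First, we construct the boundary layer of correlations around the membrane, scale by scale, with an almost optimal remainder in every $L^q$. Second, we estimate an exponential moment of the current with a parameter slightly smaller than $\eps$. By attractiveness, its logarithm is a function of the initial configuration with a very small Lipschitz constant. The measures that appear are then locally close to equilibrium, which is what makes the linear theory applicable.

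Several tools are borrowed. Corrected local equilibrium measures and the fluctuation-dissipation equation in $d\geq3$ come from \cite{emy,ly}. Our weighted estimates combine the graded sector condition of \cite{svy} with the method of Davies \cite{da}. Two-scale expansions and the comparison with independent walks were developed for reversible exclusion in \cite{fgw,gy}, and the iteration over scales follows an idea of \cite{al}. The coupling argument of Subsection~\ref{s82} is in the spirit of \cite{li,ba}.

Two questions are left open. We do not treat $d=2$, where $D$ is infinite, see \cite{mo}. Also, our result concerns small $\eps$, and we do not prove that the maximal current is monotone in $\eps$.

The text is organized in the following way. Section~\ref{s2} has the model and the results, and Section~\ref{s3} reduces them to two propositions. Sections~\ref{s4} and~\ref{s5} contain resolvent estimates and replacement lemmas for the process without membrane. In Section~\ref{s6} we construct the boundary layer, and in Section~\ref{s7} we turn it into an almost invariant measure. The two propositions are proved in Section~\ref{s8}. Standard facts are collected in the Appendix.

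\section{Definitions and Results}\label{s2}

Fix $d\geq3$ and $p_+>p_-\geq0$, and let $m=p_+-p_-$ and $s=(p_++p_-)/2$. Sites of $\bb Z^d$ are written $x=(x_1,x_\perp)$, the canonical basis is $\{e_1,\ldots,e_d\}$, and $e=e_1$. A \textit{bond} is a pair $b=(x,x')$ with $x'=x+e_i$, and it is \textit{longitudinal} if $i=1$. The longitudinal bonds with $x_1=n$ form the \textit{layer} $n$. The \textit{membrane} $\mc M$ is the layer $0$.

For $\eta\in\{0,1\}^{\bb Z^d}$, let $\eta^b$ be the configuration with the values at $x$ and $x'$ exchanged, and let $\nabla_bf(\eta)=f(\eta^b)-f(\eta)$. Given $\alpha\in(0,1]$, the \textit{ASEP with a slow membrane} is the Markov process $\{\eta_t:t\geq0\}$ with generator
\begin{equation*}
L_\alpha f=\sum_b\alpha_b\,c_b\,\nabla_bf\,,\qquad
c_b(\eta)=\begin{cases}s+\frac m2\big(\eta(x)-\eta(x')\big)&\text{if $b$ is longitudinal,}\\ 1&\text{otherwise,}\end{cases}
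\end{equation*}
where $\alpha_b=\alpha$ for $b\in\mc M$ and $\alpha_b=1$ otherwise. Thus, away from $\mc M$, particles try to jump by $\pm e$ at rate $p_\pm$, and in each other direction at rate one. We write $L=L_1$.

Let $j_b=\alpha_bc_b(\eta(x)-\eta(x'))$ be the instantaneous current, and let $Q_t$ be the net number of particles which cross the bond $(0,e)$ up to time $t$. The Bernoulli product measure $\nu_\rho$ is invariant for $L$ and carries the longitudinal current
$$\mf j(\rho)\;=\;m\rho(1-\rho)\,.$$
Denote by $\nu_{\rho_-,\rho_+}$ the product measure with density $\rho_-$ on $\{x_1\leq0\}$ and $\rho_+$ on $\{x_1\geq1\}$. Translations are denoted by $\tau_x$, and $\tau_y$ is called \textit{transversal} if $y_1=0$.

\begin{definition}
The maximal current $J(\alpha)$ is the maximum of $\int j_{(0,e)}\,d\mu$ over the probability measures $\mu$ which are invariant for $L_\alpha$ and for transversal translations.
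\end{definition}

The maximum exists by compactness. Let $\nu=\nu_{1/2}$, $\sigma_x=2\eta(x)-1$ and $w=\sigma_0\sigma_e$. The diffusion coefficient at density $1/2$ is given by the Green--Kubo formula for the process \textit{without} membrane,
\begin{equation}\label{GK}
D\;=\;s+\frac{m^2}4\,\lim_{\lambda\downarrow0}\int_0^\infty e^{-\lambda t}\sum_{x\in\bb Z^d}\bb E_\nu\big[w(\eta_0)\,\tau_xw(\eta_t)\big]\,dt\,.
\end{equation}
For $d\geq3$ the limit exists and $s\leq D<\infty$, see \cite{ly}. Our main result is the following.

\begin{theorem}\label{main}
Let $d\geq3$ and $c=1/(400d^2)$. As $\eps\downarrow0$,
\begin{equation*}
J(1-\eps)\;=\;\frac m4-\frac{m^3}{64D^2}\,\eps^2+O(\eps^{2+c})\,.
\end{equation*}
In particular, $J(1-\eps)<m/4$ for every sufficiently small $\eps>0$.
\end{theorem}

\begin{corollary}\label{jam}
There is $a_\eps=\eps m/(8D)+O(\eps^{1+c})$ such that, for $\alpha=1-\eps$ with $\eps$ small and $|\rho-1/2|<a_\eps$, the mass behind the membrane grows linearly in time:
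\begin{equation*}
\liminf_{t\to\infty}\frac1t\sum_{n\leq0}\big(\bb E_{\nu_\rho}[\eta_t(ne)]-\rho\big)\;\geq\;m\big(a_\eps^2-(\rho-1/2)^2\big)\;>\;0\,.
\end{equation*}
\end{corollary}

\section{Maximal Current and Structure of the Proof}\label{s3}

From now on $\kappa=1/(100d^2)$. The letter $C$ stands for constants depending only on $d$ and $p_\pm$, and $C_q$ may also depend on an exponent $q<\infty$.

\begin{proposition}\label{P1}
If $\alpha\in(0,1]$ and $\rho_-\geq1/2\geq\rho_+$, then $t^{-1}\bb E_{\nu_{\rho_-,\rho_+}}[Q_t]$ converges to $J(\alpha)$ as $t\to\infty$.
\end{proposition}

\begin{proposition}\label{P2}
Let $\alpha=1-\eps$ with $\eps$ small. There are densities $\rho_\pm=1/2\mp\eps m/(8D)+O(\eps^{1+\kappa})$ such that
$$\limsup_{t\to\infty}\big|t^{-1}\bb E_{\nu_{\rho_-,\rho_+}}[Q_t]-\mf j(\rho_+)\big|\;\leq\;C\eps^{2+\kappa/4}\,.$$
\end{proposition}

Theorem~\ref{main} follows at once. For the corollary, define $a_\eps>0$ by $J(1-\eps)=m/4-ma_\eps^2$. By conservation of particles, the sum in its statement equals $t\,\mf j(\rho)-\bb E_{\nu_\rho}[Q_t]$. Moreover $\limsup t^{-1}\bb E_{\nu_\rho}[Q_t]\leq J(1-\eps)$, because limit points of time averages of the law of the process are invariant.

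The remainder of this section fixes the notation for the proof of Proposition~\ref{P2}. We assume that $\eps$ is small and set
$$N\;=\;\lceil\log(1/\eps)\rceil\,.$$
We write $a\lesssim b$ if $a\leq N^Cb$, and $a\prec b$ if $a\leq\eps^{-o(1)}b$. A quantity is \textit{negligible} if it is $O(\eps^n)$ for every $n$. These relations are always uniform over the scales, bonds and boxes involved. They may depend on $q$.

Let $\|\cdot\|_q$ be the norm of $L^q(\nu)$, with $\|\cdot\|=\|\cdot\|_2$ and inner product $\<\cdot,\cdot\>$. We expand $f=\sum_Af(A)\sigma_A$ in the orthonormal basis of \textit{monomials} $\sigma_A=\prod_{x\in A}\sigma_x$, whose \textit{degree} is $|A|$. A local function is \textit{balanced} if $f(\varnothing)=0$ and $\sum_xf(\{x\})=0$. Distances are in the supremum norm, $\Lambda_r=\{x:|x-e/2|\leq r\}$, and $E_r$ is the conditional expectation under $\nu$ given the configuration in $\Lambda_r$. For $b=(x,x')$,
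$$\nabla_bf=(\sigma_x-\sigma_{x'})\,\p_bf\,,\qquad\text{where }\ \p_bf=\sum_{B\not\ni x,x'}\big(f(B\cup x')-f(B\cup x)\big)\sigma_B\,.$$
The adjoint of $L$ in $L^2(\nu)$ has rates $c_b^*(\eta)=c_b(\eta^b)$, and it decomposes as
\begin{equation*}
L^*=S+\mc A-\mc A^\dagger\,,\qquad Sf=\sum_bs_b\nabla_bf\,,\qquad\mc Af=\frac m2\sum_x(\tau_xw)\,\p_{(x,x+e)}f\,.
\end{equation*}
Here $s_b=s$ for longitudinal bonds, $s_b=1$ otherwise, and $\mc A^\dagger$ is the adjoint of $\mc A$. The operator $S$ preserves the degree and $\mc A$ raises it by one. Set
$$\mf D(f)=\sum_bs_b\|\p_bf\|^2\,,\quad\|f\|_{1,\lambda}^2=\lambda\|f\|^2+\mf D(f)\,,\quad\|v\|_{-1}=\sup_{\mf D(f)\leq1}\<v,f\>\,.$$
Since $\<f,-L^*f\>=\mf D(f)$ for local $f$,
\begin{equation}\label{energy}
(\lambda-L^*)u=v+v'\quad\Longrightarrow\quad\|u\|_{1,\lambda}\leq\lambda^{-1/2}\|v\|+\|v'\|_{-1}\,.
\end{equation}
The Markov operator $\mc R_\lambda=\lambda(\lambda-L^*)^{-1}$ is a contraction for each $\|\cdot\|_q$ and, by \eqref{energy}, for $\|\cdot\|_{1,\lambda}$.

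We also use the space $\mc H$ of square summable coefficients indexed by the sets with $|A|\geq2$ \textit{modulo translations}. A local function defines an element of $\mc H$ by adding up the coefficients of all translates of each set. The inner product is denoted by $\la\cdot,\cdot\ra$. The operators and norms above are defined on $\mc H$ by the same rules on coefficients, and the integral in \eqref{GK} is $\la w,(\lambda-L)^{-1}w\ra$. By finite speed of propagation, local functions form a core for $L$ and $L^*$ in both spaces. Finally, if $h$ is local, then $L^*h$ is balanced, and the formula for $\mc A$ gives
\begin{equation}\label{moment}
\sum_xx_i\,(L^*h)(\{x\})\;=\;-\frac m2\,\la h,w\ra\,\mathbf 1_{\{i=1\}}\,.
\end{equation}

\section{Resolvent Estimates}\label{s4}

\begin{lemma}\label{hardy}
If $f$ has degree at most $n$, then
\begin{equation*}
\sum_Af(A)^2\sum_{x\neq y\in A}\frac1{|x-y|^2}\leq Cn\,\mf D(f)\,,\qquad\|(\tau_{\pm e}-1)f\|\leq Cn\,\mf D(f)^{1/2}\,.
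\end{equation*}
The first inequality holds also in $\mc H$.
\end{lemma}

\begin{proof}
For $z\neq0$, let $P(z)^2=\sum_x\sum_{A\ni x,x+z}f(A)^2$. In $\mc H$, keep only $x=0$. If $z,z'\neq0$ are neighbors, exchanging the sites $x+z$ and $x+z'$ is a bijection $A\mapsto A'$ between the sets counted in $P(z)$ and in $P(z')$. Hence
$$|P(z)-P(z')|^2\leq\sum_x\sum_{A\ni x,x+z}\big(f(A)-f(A')\big)^2\,.$$
When we sum over $z$ and $z'$, each pair $(A,A')$ occurs at most $Cn$ times. The first claim now follows from Hardy's inequality $\sum P(z)^2/(1+|z|^2)\leq C\sum|\nabla P|^2$ on $\bb Z^d$, after setting $P(0)=P(e)$.

For the second claim, transform $A$ into $A+e$ by moving its points one at a time, in decreasing lexicographic order. There are at most $n$ steps, and the set reached at a given step determines $A$. It remains to apply the Cauchy--Schwarz inequality.
\end{proof}

We note three consequences. If $v$ has degree at most $n$ and each of its monomials contains two points within distance $r$, then
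\begin{equation}\label{pair}
\|v\|_{-1}\;\leq\;Cr\sqrt n\,\|v\|\,.
\end{equation}
Applying the lemma in each degree, we get $\|f/\diam\|^2\leq C\,\mf D(f)$ in $\mc H$. Finally, the definition of $\mc A$ gives
\begin{equation}\label{Adag}
\|\mc A^\dagger f\|_{-1}^2\;\leq\;C\sum_Af(A)^2\,\#\{x:x,x+e\in A\}\,.
\end{equation}
Since $\mf D(f)\leq Cn\|f\|^2$ in degree at most $n$, we obtain there $\|L^*f\|\leq Cn\,\mf D(f)^{1/2}$.

Below, a function of sets acts on $f$ by multiplying its coefficients.

\begin{lemma}\label{weight}
There is $c_0\in(0,1)$ with the following property, both in $L^2(\nu)$ and in $\mc H$. Suppose that $|\omega'(A')-\omega'(A)|\leq\theta(A)\leq1$ whenever $A'$ is obtained from $A$ by moving a point to a neighboring site, or by adding a neighbor of a point. For $a,a'\geq0$, set
$$\omega(A)=\min\big\{c_0a',\ \max\{c_0(\sqrt{|A|}-a)_+,\ \omega'(A)\}\big\}\,,\qquad\Omega=e^\omega\,.$$
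Then, for all local $f$ of mean zero,
$$\<\Omega^2f,-L^*f\>\;\geq\;\tfrac12\mf D(\Omega f)-C(a+a')^4\,\|\theta\,\Omega f\|^2\,.$$
\end{lemma}

\begin{proof}
Let $g=\Omega f$, with part $g_n$ of degree $n$, and let $\bar n=(a+a')^2$. Since $\omega$ is constant for $|A|>\bar n$, we may put $\theta=0$ on those sets. A move changes $\omega$ by at most $\theta(A)$, and an addition changes it by at most $\theta(A)+c_0|A|^{-1/2}$.

The operator $S$ contributes a sum, over pairs $A,A'$ related by a move along a bond $b$, of the terms
$$s_b\big[(g(A)-g(A'))^2-2\big(\cosh(\omega(A)-\omega(A'))-1\big)g(A)g(A')\big]\,.$$
This sum is at least $\mf D(g)-C\bar n\|\theta g\|^2$. Next, write $x'=x+e$ and $A=B\cup\{x,x'\}$. Up to a sign, $\mc A-\mc A^\dagger$ contributes
\begin{align*}
m\sum_x\sum_{B\not\ni x,x'}g(A)\Big[&\sinh\big(\omega(A)-\omega(B\cup x')\big)g(B\cup x')\\
&-\sinh\big(\omega(A)-\omega(B\cup x)\big)g(B\cup x)\Big]\,.
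\end{align*}
If $|B|=n-1$, the bracket is bounded in modulus by a constant times
$$c_0n^{-1/2}\,|g(B\cup x')-g(B\cup x)|+|\theta g|(B\cup x)+|\theta g|(B\cup x')\,.$$
By the Cauchy--Schwarz inequality and Lemma~\ref{hardy}, the whole sum is at most
$$C\sum_n\big(n\,\mf D(g_{n+1})\big)^{1/2}\Big(c_0n^{-1/2}\mf D(g_n)^{1/2}+n^{1/2}\|\theta g_n\|\Big)\,.$$
This is bounded by $Cc_0\mf D(g)+C\bar n\,\mf D(g)^{1/2}\|\theta g\|$. Taking $c_0$ small concludes the proof.
\end{proof}

Define $\|f\|_{[a]}^2=\sum_A\exp\{2c_0(\sqrt{|A|}-a)_+\}f(A)^2$. Taking $\omega'=0$ and letting $a'\to\infty$, we see that $\mc R_\lambda$ \textit{is a contraction for} $\|\cdot\|_{[a]}$.

The lemma also localizes the resolvent in space. Let $\lambda\leq1$, $a\leq N^3$ and $a'=N^2$, and let $\omega'(A)=\sqrt\lambda N^{-7}\max_{x\in A}\operatorname{dist}(x,\Lambda_r)$. The error term is then at most $C\lambda N^{-2}\|\Omega f\|^2$, so $\|\Omega\mc R_\lambda f\|\leq(1+1/N)\|\Omega f\|$. Consequently, if $f$ has mean zero and is supported in $\Lambda_r$,
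\begin{equation}\label{local}
\|(1-E_{r'})\mc R_\lambda^if\|\;\leq\;Ce^{-c_0N^2}\|f\|_{[a]}\qquad\text{for }i\leq N,\ \ r'\geq r+N^9\lambda^{-1/2}\,.
\end{equation}

The last estimate of this section is the forward-backward martingale bound, known as the It\^o trick, see \cite{gj}.

\begin{lemma}\label{ito}
If $v$ has degree at most two, $\lambda\leq1$ and $q\geq2$, then $\|\mc R_\lambda v\|_q\leq C_q\sqrt\lambda\,\|v\|_{-1}$.
\end{lemma}

\begin{proof}
By approximation, we may assume that $v=-Sg$ with $g$ local of degree at most two, so that $\|v\|_{-1}^2=\mf D(g)$. Run the stationary process with generator $L^*$. Then $2\int_0^tv(\eta_u)\,du$ is the sum of the Dynkin martingales of $g$ for this process and for its time reversal. By the Burkholder--Rosenthal inequality, each of them has $L^q$ norm at most $C_q(1+\sqrt t)(\sum_b\|\nabla_bg\|_q^2)^{1/2}$. By Proposition~\ref{A1}(i), this is at most $C_q(1+\sqrt t)\,\mf D(g)^{1/2}$. Now use $\mc R_\lambda v=\lambda^2\int_0^\infty e^{-\lambda t}\int_0^te^{uL^*}v\,du\,dt$.
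\end{proof}

\section{Replacement Lemmas}\label{s5}

Here we replace the resolvent of the ASEP by that of independent random walks. Define
$$\zeta=\sigma_0-\sigma_e\,,\qquad W=s\zeta+\frac m2\,w\,,$$
so that $c^*_{(0,e)}\,\zeta=W-m/2$. Fix also
$$\lambda_0=\exp(-N^{3/4})\,,\qquad\ell_0=N^7\lambda_0^{-1/2}\,,\qquad\gamma=\exp(-c_1N^{1/4})\,,$$
where $c_1>0$ is a small constant. Note that $\ell_0\prec1$, and that $\gamma$ is smaller than any negative power of $N$.

\begin{lemma}\label{corr}
There are $D_*\in[s,C]$ and balanced functions $g,v_0,\ldots,v_d$, supported in $\Lambda_{2\ell_0}$, of degree at most $2N^4$ and norm at most $\ell_0^C$, such that
\begin{equation}\label{fdt}
W+L^*g-D_*\zeta\;=\;v_0+\sum_{i=1}^d(\tau_{e_i}-1)v_i\,.
\end{equation}
Moreover, $\ell_0\|v_0\|\lesssim\gamma$, and each monomial of $v_0$ contains the origin and at least one other point.
\end{lemma}

\begin{proof}
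Let $u=(\lambda_0-L^*)^{-1}w$ in $\mc H$. Apply Lemma~\ref{weight} with $a=0$, $a'=N^{1/4}$ and $\omega'=\beta N^{-1/2}\log\diam$, so that $\theta=2\beta N^{-1/2}/\diam$. If $\beta$ is a small constant, the error term is at most $\mf D(\Omega f)/4$. Since $\|\Omega w\|_{-1}\leq C$, we get $\|\Omega u\|_{1,\lambda_0}\leq C$. On sets of diameter at least $\lambda_0^{-1/4}$ we have $\Omega\geq1/\gamma$, if $c_1$ is small. On the other sets we use $\|u/\diam\|\leq C$. Altogether,
$$\sqrt{\lambda_0}\,\|u\|\;\leq\;C\gamma\,.$$

Let $\hat u$ be the restriction of $u$ to the sets with $|A|\leq N^4$ and $\diam A\leq\ell_0$. Lemma~\ref{weight} with $a=0$, $a'=N^2$ and $\omega'=\sqrt{\lambda_0}N^{-5}\diam$ shows that $\|u-\hat u\|$ is negligible. Now $w+L^*\hat u$ is the part of degree at most $N^4+1$ of $\lambda_0u-L^*(u-\hat u)$. Hence its norm in $\mc H$ is at most $C\sqrt{\lambda_0}\,\gamma$.

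Represent each class of sets by the set whose lexicographically smallest point is the origin. This turns $\frac m2\hat u$ and $\frac m2(w+L^*\hat u)$ into local functions $g$ and $v_0$. Let $D_*=s+\frac{m^2}4\la u,w\ra$, which lies in $[s,C]$. The part of degree at least two of $W+L^*g-D_*\zeta-v_0$ vanishes in $\mc H$. Translating its monomials step by step to their representatives, we write it as $\sum_i(\tau_{e_i}-1)v_i$. By \eqref{moment}, the coefficients of the linear part have zero sum and zero first moments. Therefore this part has the same form, with balanced linear $v_i$. These operations increase norms by a factor of at most $\ell_0^C$.
\end{proof}

For a family of functions $G=(G_x)_{x\in\bb Z^d}$ and a local function $v$, define
$$I_G(v)=\sum_x(\tau_xv)\,G_x\,,\qquad\|G\|^2=\sum_x\|G_x\|^2\,,$$
$$\|\nabla G\|^2=\sum_x\Big(\mf D(G_x)+\sum_{i=1}^d\|G_{x+e_i}-G_x\|^2\Big)\,.$$
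A function $\varphi:\bb Z^d\to\bb R$ is regarded as a family of constants.

\begin{lemma}\label{twoscale}
Suppose that each $G_x$ has degree at most $N^7$ and does not depend on the sites of $x+\Lambda_{3\ell_0}$. Then $\|I_G(g)\|\leq\ell_0^C\|G\|$ and
$$\big\|I_G(W-D_*\zeta)+L^*I_G(g)\big\|_{-1}\;\lesssim\;\gamma\|G\|+\ell_0^C\|\nabla G\|\,.$$
\end{lemma}

\begin{proof}
Let $v$ be one of $g,v_0,\ldots,v_d$. Let $G'$ be any family of degree at most $2N^7$ such that $G'_x$ does not depend on $x+\Lambda_{2\ell_0}$. A monomial $\sigma_A$ occurs in $(\tau_xv)G'_x$ only if $x+\Lambda_{2\ell_0}$ meets $A$, and for $v=v_0$ only if $x\in A$. By the Cauchy--Schwarz inequality,
$$\|I_{G'}(v)\|\leq\ell_0^C\|G'\|\,,\qquad\|I_{G'}(v_0)\|\lesssim\|v_0\|\,\|G'\|\,.$$
By \eqref{pair}, we get $\|I_{G'}(v_0)\|_{-1}\lesssim\gamma\|G'\|$. We also have $\|I_{G'}(v)\|_{-1}\leq\ell_0^C\|G'\|$. For the part of $v$ of degree at least two, this is again \eqref{pair}. The linear part is a combination of differences $\sigma_z-\sigma_{z'}$ along bonds $b=(z,z')$, and $\<(\sigma_z-\sigma_{z'})H,f\>=-\<H,\p_bf\>$ if $H$ does not depend on $z,z'$.

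No bond touches the supports of both $\tau_xg$ and $G_x$, so the Leibniz rule holds for their product. By \eqref{fdt}, the function to be estimated equals
$$I_G(v_0)+\sum_{i=1}^d\sum_x(\tau_xv_i)(G_{x-e_i}-G_x)+\sum_x(\tau_xg)\,L^*G_x\,.$$
Since $\|L^*G_x\|^2\lesssim\mf D(G_x)$, the previous bounds finish the proof.
\end{proof}

Let $\Delta$ be the generator of $n$ independent random walks on $\bb Z^d$, with rate $D_*$ on longitudinal bonds and rate one on the others. Let $\bar{\mc R}_\lambda=\lambda(\lambda-\Delta)^{-1}$. For a symmetric function $f$ on $(\bb Z^d)^n$, put $\|f\|^2=\frac1{n!}\sum f^2$. Its restriction to distinct points defines a function $\Pi f\in L^2(\nu)$ of degree $n$, and $\|\Pi f\|\leq\|f\|$.

\begin{lemma}[Replacement lemma]\label{repl}
There is $C_1$ such that, for $\lambda\leq\ell_0^{-C_1}$ and $2\leq n\leq N^7$,
\begin{align}
\|\mc R_\lambda I_\varphi(W-D_*\zeta)\|&\;\lesssim\;\sqrt\lambda\,\big(\gamma\|\varphi\|+\ell_0^C\|\nabla\varphi\|\big)\,,\label{r1}\\
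\|\mc R_\lambda\Pi f-\Pi\bar{\mc R}_\lambda f\|&\;\lesssim\;\gamma\,\|f\|\,.\label{r2}
\end{align}
\end{lemma}

\begin{proof}
The bound \eqref{r1} follows from Lemma~\ref{twoscale}, from \eqref{energy} and from $\mc R_\lambda L^*=\lambda(\mc R_\lambda-1)$.

For \eqref{r2}, assume $\|f\|=1$ and let $\bar F=\bar{\mc R}_\lambda f$ and $F=\Pi\bar F$. By the Fourier transform, first differences of $\bar F$ have norm at most $C\sqrt\lambda$, and second differences have norm at most $C\lambda$. Let $\Gamma_r\subset(\bb Z^d)^n$ be the set where two of the $n$ points are within distance $r$. Then
\begin{equation}\label{contact}
\|\mathbf 1_{\Gamma_{4\ell_0}}\nabla\bar F\|\lesssim\ell_0\lambda\,,\qquad\|\mathbf 1_{\Gamma_1}\bar F\|\lesssim\lambda^{3/4}\,.
\end{equation}
The first bound is Hardy's inequality in one of the $n$ variables. The second holds because, for a single walk in $d\geq3$, the operator $\bar{\mc R}_\lambda$ maps $\ell^2$ to $\ell^\infty$ with norm at most $C\lambda^{3/4}$.

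Let $G_x$ be obtained from $\p_{(x,x+e)}F$ by deleting the monomials which meet $x+\Lambda_{3\ell_0}$. Then $\|G\|\lesssim\sqrt\lambda$. Each coefficient entering $\|\nabla G\|$ is a second difference of $\bar F$, or a first difference at a point of $\Gamma_{4\ell_0}$. Hence $\|\nabla G\|\lesssim\ell_0\lambda$. Write $S_*$ for the operator $S$ with $D_*$ in place of $s$. Then
\begin{align*}
L^*F&=\Pi\Delta\bar F+I_G(W-D_*\zeta)+v-\mc A^\dagger F\,,\\
v&=\big(S_*F-\Pi\Delta\bar F\big)+\sum_x\tau_x(W-D_*\zeta)\,\big(\p_{(x,x+e)}F-G_x\big)\,.
\end{align*}
The function $v$ involves only first differences of $\bar F$ on $\Gamma_{4\ell_0}$, and each of its monomials has two points within distance $4\ell_0$. By \eqref{contact}, \eqref{pair} and \eqref{Adag}, we have $\|v\|_{-1}\lesssim\ell_0^2\lambda$ and $\|\mc A^\dagger F\|_{-1}\lesssim\lambda^{3/4}$. Together with Lemma~\ref{twoscale}, this gives
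$$(\lambda-L^*)\big(F+I_G(g)\big)=\lambda\Pi f+\lambda I_G(g)+v'\,,\qquad\|v'\|_{-1}\lesssim\sqrt\lambda\,\big(\gamma+\ell_0^C\lambda^{1/4}\big)\,.$$
Since $\|I_G(g)\|\leq\ell_0^C\sqrt\lambda$, the claim follows from \eqref{energy}.
\end{proof}

\section{Construction of the boundary layer}\label{s6}

We write $f\simeq f'$ if $f-f'$ is a finite sum of terms $\tau_yv-v$, with $v$ local and $\tau_y$ transversal. Let $\Theta$ be the symmetry $(\Theta\eta)(x)=1-\eta(1-x_1,x_\perp)$. It preserves $\nu$, $\zeta$ and $W$, and it commutes with $L^*$. For $\varphi:\bb Z^d\to\bb R$, put $\bar\varphi(n)=\sum_{x_1=n}\varphi(x)$. A bond $(x,x')$ lies \textit{over} a set $B\subset\bb Z^{d-1}$ if $x_\perp\in B$. Sums over $y$ run over transversal translations.

\begin{proposition}\label{layer}
There are powers of two $r_0<r_1<\cdots<r_k=R$, with $k\leq N$, $r_0\prec1$ and $R\leq\eps^{-2/d+4\kappa}\prec R$, with the following property. There are $\Theta$-invariant functions $h_j$ and $z$ of mean zero, supported in $\Lambda_{r_j}$ and $\Lambda_R$ respectively, and functions $\varphi_j$ supported in $\Lambda_{r_j/2}$ with $\bar\varphi_j$ even, such that
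\begin{equation}\label{lin}
\frac m2\,\zeta+\sum_{j=1}^k\big(L^*h_j+I_{\varphi_j}(W)\big)\;\simeq\;z\,,
\end{equation}
\begin{equation}\label{jump}
\varphi_*\;:=\;\sum_{j=1}^k\sum_n\bar\varphi_j(n)\;=\;-\frac m{2D}+O(\eps^\kappa)\,.
\end{equation}
For every $q<\infty$,
\begin{equation}\label{b1}
\|z\|_q\prec R^{-d}\,,\qquad\|h_j\|_q\prec r_j^{2-d}\,,\qquad|\bar\varphi_j|\prec r_j^{-d/2}\,.
\end{equation}
Moreover, let $X_b^j=\sum_y\nabla_b\tau_yh_j+\bar\varphi_j(x_1)(\sigma_x-\sigma_{x'})\mathbf 1_{\{b\text{ longitudinal}\}}$. Then, for every bond $b$ and every cube $B\subset\bb Z^{d-1}$ of side $r_j$,
\begin{equation}\label{b2}
\|X_b^j\|\prec r_j^{-d/2}\,,\qquad\Big\|\Big(\sum_{b\text{ over }B}|X_b^j|^2\Big)^{1/2}\Big\|_q\prec r_j\,.
\end{equation}
\end{proposition}

\begin{proof}
Let $M=\exp(N^{1/8})$. Let $r_0$ be a power of two of order $\ell_0^{C_2}$, with $C_2$ a large constant, and let $r_j/r_{j-1}$ be a fixed power of two in $[4N^9M,8N^9M]$. Let $k$ be the last index with $r_k\leq\eps^{-2/d+4\kappa}$. Then $k\leq N^{7/8}$, so that $N^{Ck}\prec1$ and $M^j\leq r_j\prec M^j$. We set $a_j=(j+1)N^2$.

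\smallskip
\textit{Step 1: passing from one scale to the next.} Fix $1\leq j\leq k$ and write $r=r_{j-1}$, $\lambda=(Mr)^{-2}$ and $\mc R=\mc R_\lambda$. Let $f$ have mean zero and be supported in $\Lambda_r$. Decompose it orthogonally as
$$f=f^\circ+f^{(1)}+f^{(\geq2)}\,,$$
where $f^\circ$ is a multiple of $\sum_{x\in\Lambda_r}\sigma_x$, the function $f^{(1)}$ is linear and balanced, and $f^{(\geq2)}$ is the part of degree at least two. Choose a probability vector $\chi$ on $[-r,r]^{d-1}$ with $\chi\leq Cr^{1-d}$ and $|\nabla\chi|\leq Cr^{-d}$ on $\bb Z^{d-1}$. Put
$$\varphi(x)=-\frac{\chi(x_\perp)}{D_*}\sum_{x'':\,x''_1\leq x_1}f^{(1)}(\{x''\})\,.$$
Then $f^{(1)}\simeq-D_*I_\varphi(\zeta)$, and the Cauchy--Schwarz inequality gives
\begin{equation}\label{phi}
|\bar\varphi|\leq Cr^{d/2}\|f\|\,,\qquad\|\varphi\|\leq Cr\|f\|\,,\qquad\|\nabla\varphi\|\leq C\|f\|\,.
\end{equation}
We define a linear map $T_j$ by
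$$\tilde f=f^{(\geq2)}+I_\varphi(W-D_*\zeta)\,,\qquad T_jf=E_{r_j}\mc R^N\tilde f\,.$$
Note that $\tilde f$ is balanced and that $\tilde f\simeq f-f^\circ+I_\varphi(W)$. By \eqref{pair} and the definition of $\zeta$, we have $\|I_\varphi(W-D_*\zeta)\|_{-1}\leq C\|\varphi\|$. Thus Lemma~\ref{ito} and Proposition~\ref{A1}(i) give, for $q\geq2$,
\begin{equation}\label{Tq}
\|T_jf\|_q\;\leq\;\|\mc R\tilde f\|_q\;\leq\;C_q\|f\|_q\,.
\end{equation}

We claim that $T_j=T_j'+T_j''$, where
\begin{equation}\label{split}
\|T_j'f\|_{[a_j]}+\|T_j'f\|_q\leq C_qM^{-d}\|f\|\,,\qquad\|T_j''f\|_{[a_j]}\leq\sqrt\gamma\,\|f\|_{[a_{j-1}]}\,.
\end{equation}
Regard the part $f^{(n)}$ of degree $n\geq2$ as a symmetric function vanishing on the diagonals, and set
$$T_j'f=E_{r_j}\sum_{2\leq n\leq a_j^2}\Pi\int_1^\infty\frac{t^{N-1}e^{-t}}{(N-1)!}\;e^{t\Delta/\lambda}f^{(n)}\,dt\,.$$
For one walk and $t\geq1$, the operator $e^{t\Delta/\lambda}$ maps $\ell^2(\Lambda_r)$ to $\ell^2$ with norm at most $CM^{-d/2}$. So the term of degree $n$ has norm at most $(CM^{-d/2})^n\|f\|$, and Proposition~\ref{A1}(i) yields the first bound in \eqref{split}.

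If the integral started at zero, it would equal $\bar{\mc R}_\lambda^Nf^{(n)}$, and the missing part has weight at most $1/N!$. The part of $f$ of degree above $a_j^2$ has norm at most $e^{-c_0N^2}\|f\|_{[a_{j-1}]}$. Using \eqref{r2} $N$ times, and \eqref{r1} with \eqref{phi}, we therefore get $\|T_j''f\|\lesssim\gamma\|f\|_{[a_{j-1}]}$, provided $C_2$ is large. This controls $\|T_j''f\|_{[a_j]}$ in degrees up to $a_j^2$. In higher degrees $T_j''f$ coincides with $T_jf$, and the contribution is at most
$$e^{-c_0N^2}\|T_jf\|_{[a_{j-1}]}\leq e^{-c_0N^2}\|\tilde f\|_{[a_{j-1}]}\leq Cr\,e^{-c_0N^2}\|f\|_{[a_{j-1}]}\,.$$
This proves \eqref{split}.

\smallskip
\textit{Step 2: iteration.} Let $f_0=\frac m2\zeta$ and $f_j=T_jf_{j-1}$. Since $\sqrt\gamma\leq M^{-d}$, we get from \eqref{split} that
$$\|f_j\|_{[a_j]}\leq C^{j+1}M^{-dj}\prec r_j^{-d}\,.$$
We now show that also $\|f_j\|_q\prec r_j^{-d}$. Let $n=\lceil N^{13/16}\rceil$, so that $M^n\prec1$ while $\gamma^n$ is negligible. For $j\leq n$, the claim follows from \eqref{Tq}. For $j>n$, write
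$$f_j=T_j''\cdots T''_{j-n+1}f_{j-n}+\sum_{i=j-n+1}^jT_j\cdots T_{i+1}\,T_i'\,T''_{i-1}\cdots T''_{j-n+1}f_{j-n}\,.$$
By \eqref{Tq} and \eqref{split}, each term of the sum has $L^q$ norm at most $C_q^jM^{-d(j-n)}\prec r_j^{-d}$. The first term is negligible in $L^2$ and has $L^{2q}$ norm at most $C_q^j$. By interpolation, it is negligible in $L^q$.

\smallskip
\textit{Step 3: the identity \eqref{lin}.} Let $\varphi_j$ and $\tilde f$ be given by Step 1 for $f=f_{j-1}$, and define
$$h_j^\infty=\lambda^{-1}\sum_{i=1}^N\mc R^i\tilde f\,,\qquad h_j=E_{r_j-1}h_j^\infty\,.$$
Then $\tilde f+L^*h_j^\infty=\mc R^N\tilde f$, and $\|h_j^\infty-h_j\|$ is negligible by \eqref{local}. The operator $E_{r_j}L^*$ has norm at most $Cr_j^d$ in $L^2$. Hence $f_j-\tilde f-L^*h_j$ is negligible in $L^2$. Since $\tilde f+L^*h_j$ is balanced, $f_j^\circ$ is negligible too. These errors have $L^q$ norms at most $C_q\eps^{-C}$ for all $q$, so they are negligible in each $L^q$. Up to such errors,
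$$f_j\simeq f_{j-1}+L^*h_j+I_{\varphi_j}(W)\,.$$
Summing over $j$ gives \eqref{lin}, where $z$ is $f_k$ plus the errors. The bounds \eqref{b1} follow from Step 2, \eqref{phi} and \eqref{Tq}.

\smallskip
\textit{Step 4: the bounds \eqref{b2}.} The terms with $\bar\varphi_j$ satisfy \eqref{b2} by \eqref{b1}, so we consider those with $h_j$. By \eqref{energy} and \eqref{phi},
$$\mf D(h_j^\infty)\prec r_j^{2-2d}\,,\qquad\mf D\big((\tau_e-1)h_j^\infty\big)\prec r_j^{-2d}\,.$$
For the second bound we used that $\tau_e$ commutes with $\mc R$, that $\|(\tau_e-1)v\|_{-1}\leq Cn\|v\|$ in degree at most $n$ by Lemma~\ref{hardy}, and that the part of $f_{j-1}$ of degree above $a_j^2$ is negligible. Let $P(n)^2=\sum_{b:\,x_1=n}\|\p_bh_j^\infty\|^2$. Then
$$\sup_nP(n)^2\leq2\Big(\sum_nP(n)^2\Big)^{1/2}\Big(\sum_n|P(n+1)-P(n)|^2\Big)^{1/2}\prec r_j^{1-2d}\,.$$
Only $Cr_j^{d-1}$ values of $y$ contribute to $X_b^j$, so the Cauchy--Schwarz inequality gives the first bound in \eqref{b2}.

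For the second bound, fix $\beta>0$ and let $t=\eps^\beta$. Let $O$ be the Markov operator which resamples each site independently with probability $1-e^{-t}$. It multiplies the part of degree $n$ by $e^{-tn}$. Apply Bessel's inequality under the product law of the resampled configuration, for the orthogonal polynomials of degrees one and two. This gives the pointwise bound
$$\sum_b|\nabla_bOv|^2\;\leq\;Ct^{-2}\,O(v^2)\,.$$
Write $h_j=Ov+(1-O)^nh_j$, where $v=\sum_{i<n}(1-O)^ih_j$ satisfies $\|v\|_q\leq2^n\|h_j\|_q$. Since $\|h_j\|_{[a_j]}\leq\eps^{-C}$, the function $(1-O)^nh_j$ has $L^2$ norm at most $\eps^{-C}(tN^7)^n$ plus a negligible term. Its $L^{2q}$ norm is at most $2^n\|h_j\|_{2q}$. For a large fixed $n$, its $L^q$ norm is thus at most $\eps^{10d}$. As $\beta$ is arbitrary,
$$\Big\|\Big(\sum_b|\nabla_bh_j|^2\Big)^{1/2}\Big\|_q\prec r_j^{2-d}\,.$$
Summing over the $Cr_j^{d-1}$ relevant translates completes the proof of \eqref{b2}.

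\smallskip
\textit{Step 5: the value of $\varphi_*$.} Let $h=\sum_jh_j$. We read \eqref{lin} in $\mc H$, and we also take the first moment of its linear part using \eqref{moment}. This gives
$$\frac m2\varphi_*w+L^*h=z\ \text{ in }\mc H\,,\qquad\frac m2+s\varphi_*+\frac m2\la h,w\ra=-\sum_xx_1z(\{x\})\,.$$
Both the last sum and the norm $\|z\|_{-1}$ in $\mc H$ are at most $CR^{1+d/2}\|z\|\prec R^{-1/2}$, hence $O(\eps^\kappa)$. For $\lambda>0$, let $u_\lambda=(\lambda-L)^{-1}w$ in $\mc H$, so that $\|u_\lambda\|_{1,\lambda}\leq C$. Then
$$\la h,w\ra=\la(\lambda-L^*)h,u_\lambda\ra=\lambda\la h,u_\lambda\ra+\frac m2\varphi_*\la w,u_\lambda\ra-\la z,u_\lambda\ra\,.$$
Letting $\lambda\downarrow0$ and recalling \eqref{GK}, we obtain $m/2+D\varphi_*=O(\eps^\kappa)$.

Finally, we average $h_j$, $\varphi_j$ and $z$ with their images under $\Theta$, which acts on $\varphi_j$ by $x_1\mapsto-x_1$. This gives the stated symmetries and preserves all the other claims.
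\end{proof}

\section{An almost invariant measure}\label{s7}

In this section $\alpha=1-\eps$, and we work on the cylinder $\bb Z\times(\bb Z/K\bb Z)^{d-1}$, where $K\geq\eps^{-2}$ is a power of two. All bounds are uniform in $K$. A \textit{cube} is a dyadic cube of $(\bb Z/K\bb Z)^{d-1}$. For a cube $B$ of side $\ell$, we write
$$nB=\{x:\ |x_1-1/2|\leq n\ell,\ \operatorname{dist}(x_\perp,B)\leq n\ell\}\,.$$
Let $\ell_1$ and $\ell_2$ be powers of two of order $\eps^{-2/d+2\kappa}$ and $\eps^{-2/d-\kappa/d}$, respectively. Set
$$\delta=\eps^{1+\kappa}\,,\qquad\theta_\ell=\eps^{1-\kappa}\ell^{(d-1)/2}\,.$$
For $\ell\leq\ell_2$, both $\theta_\ell$ and $\delta\ell^{d/2}$ are $O(\eps^{\kappa/2})$.

Define $u:\bb Z\to\bb R$ by $u(n+1)-u(n)=\sum_j\bar\varphi_j(n)$ and $u(1-n)=-u(n)$. By \eqref{b1}, the total variation of $u$ is $\prec1$. Let $\tilde\nu$ be the product measure under which $\sigma_x$ has mean $\tanh(\eps u(x_1))$. It is $\Theta$-invariant, and its density for $\pm x_1\geq R$ is
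\begin{equation}\label{rho}
\rho_\pm=\frac12\pm\frac12\tanh\frac{\eps\varphi_*}2=\frac12\mp\frac{\eps m}{8D}+O(\eps^{1+\kappa})\,.
\end{equation}

For each cube $B$ of side $R$, let $U_B=\eps\sum_j\sum_{y\in B}\tau_yh_j$. For fixed $j$, the sums of $\tau_yh_j$ over subcubes of side $r_j$ are centered, finitely dependent and of $L^q$ norm $\prec r_j$. As $d\geq3$, Proposition~\ref{A1}(ii) gives $\|U_B\|_q\prec\eps R^{(d-1)/2}$. Let $\hat U_B$ be $U_B$ truncated at $\pm\theta_R$. Then $\nu(\hat U_B\neq U_B)$ is negligible. Our approximation of the stationary state is the probability measure
$$d\psi\;\propto\;\exp\Big\{\sum_B\hat U_B\Big\}\,d\tilde\nu\,.$$

Let $Z_b=\log\big(d\psi(\eta^b)/d\psi(\eta)\big)$. Note that $|Z_b|\leq1$, and that $Z_b=0$ for $|x_1|>R$. A change of variables shows that, for local $f$,
\begin{equation}\label{V}
\int L_\alpha f\,d\psi=\int fV\,d\psi\,,\qquad V=\sum_b\alpha_bc_b^*\big(e^{Z_b}-1\big)+\frac{\eps m}2\sum_y\tau_y\zeta+\text{const}\,.
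\end{equation}
Indeed, the sum of $c_b^*-c_b$ over a long slab telescopes to its two ends, which are independent of $f$ under $\psi$, and $c_b-c_b^*=\frac m2(\sigma_x-\sigma_{x'})$ on $\mc M$. Taking $f=1$ gives $E_\psi[V]=0$.

Call a continuous function $F$ \textit{admissible} if changing one site changes $F$ by at most $\delta$. Given such an $F$, define the probability measure $d\mu\propto e^{2F}d\psi$ and the energy $\mf E=\sum_bE_\mu[(\nabla_bF)^2]$. The goal of this section is the next estimate.

\begin{proposition}\label{key}
For every admissible $F$,
$$|E_\mu[V]|\;\leq\;\eps^\kappa\,\mf E+C\,\delta\,\eps^{2+\kappa/4}K^{d-1}\,.$$
\end{proposition}

\subsection{Local comparison}
In this subsection, norms and covariances refer to $\tilde\nu$. Let $B$ be a cube of side $\ell\in[R,\ell_2]$. Given the configuration outside $5B$, write the conditional laws of $\psi$ and $\mu$ in $5B$ as $\Psi\tilde\nu$ and $\Phi\Psi\tilde\nu$. Thus $\Phi$ is proportional to $e^{2F}$.

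A \textit{cell} is a set $\{|x_1-1/2|\leq R,\ x_\perp\in B'\}$, with $B'$ a cube of side $R$. Changing the configuration in one cell changes $\log\Psi$ by at most $C\theta_R$. By Proposition~\ref{A1}(iii), uniformly in the outer configuration,
\begin{equation}\label{dens}
\|\Psi-1\|_q\leq C_q\theta_\ell\,,\qquad\|\Phi-1\|_q\leq C_q\,\delta\ell^{d/2}\,.
\end{equation}

\begin{lemma}\label{cond}
If $\ell\geq\eps^{-\kappa}R$ and $G$ is supported in $3B$, then
$$E_\mu[G]-E_\psi[G]=E_\mu\big[\Cov(G,\Phi)\big]+O\big(\Cov(G,G)^{1/2}\,\theta_\ell\,\delta\ell^{d/2}\big)\,.$$
\end{lemma}

\begin{proof}
We may assume $E_{\tilde\nu}[G]=0$. The conditional expectations of $G$ under $\mu$ and $\psi$ differ by $E_{\tilde\nu}[G\Psi(\Phi-1)]$. By \eqref{dens}, this is $\Cov(G,\Phi)$ up to the stated error.

It remains to see that the conditional expectation under $\psi$ is almost constant. Condition first on the configuration outside $4B$. This gives a function bounded by $C\|G\|$, which depends only on cells within distance $2R$ of $4B$. Apply Theorem~\ref{A3} to it, with cells as spins and $\theta=C\theta_R$. The dependence on the configuration outside $5B$ is then $\|G\|$ times a negligible factor.
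\end{proof}

For a cube $B_1$ of side $r'$, let $\mf E(B_1)=\sum_{b\subset3B_1}E_\mu[(\nabla_bF)^2]+\delta^2\eps^{3/2}(r')^{d-1}$.

\begin{lemma}\label{cov}
Let $B_0\subset B_1\subset B$ be cubes of sides $r\leq r'\leq\ell$, and let $G$ be supported in $3B_0$. Then, for $q>1$,
\begin{equation}\label{ca}
|\Cov(G,\Phi)|\;\leq\;C_q\|G\|_q\;\delta r^{d/2}\,.
\end{equation}
If moreover $G$ is $\Theta$-invariant, then
\begin{equation}\label{cb}
\big|E_\mu[\Cov(G,\Phi)]\big|\;\leq\;C\|G\|\,\Big(r'\,\mf E(B_1)^{1/2}+\delta\,r^d(r')^{-d/2}\Big)\,.
\end{equation}
\end{lemma}

\begin{proof}
Any conditional expectation of $\Phi$ under $\tilde\nu$, given a set of sites, has a logarithm which changes by at most $2\delta$ per site. Conditioning on $3B_0$, we obtain \eqref{ca} from Proposition~\ref{A1}(iii) and H\"older's inequality.

For \eqref{cb}, let $\xi_x$ be $\sigma_x$ normalized to have mean zero and variance one under $\tilde\nu$. Expand the conditional expectation of $\Phi$ given $3B_1$ as $\bar\Phi=\sum_A\bar\Phi(A)\prod_{x\in A}\xi_x$. Its standard deviation is at most $C\delta(r')^{d/2}$. Let $\Phi^{\rm sym}$ be obtained by replacing each coefficient by the average of the coefficients of the same degree.

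The linear part of $\Phi^{\rm sym}$ is odd under $\Theta$, hence uncorrelated with $G$. In each degree $n\geq2$, the sets contained in $3B_0$ form a fraction at most $C(r/r')^{2d}$ of all sets. Therefore
$$|\Cov(G,\Phi^{\rm sym})|\leq C\|G\|\,(r/r')^d\,\delta(r')^{d/2}\,.$$

By Theorem~\ref{A2}, we have $\|\bar\Phi-\Phi^{\rm sym}\|^2\leq C(r')^2\sum_{b\subset3B_1}\sum_A(\bar\Phi(A^b)-\bar\Phi(A))^2$. Fix $b=(x,x')$ and write $\bar\Phi=\Phi_0+\xi_x\Phi_1+\xi_{x'}\Phi_2+\xi_x\xi_{x'}\Phi_3$, with $\Phi_i$ independent of $x$ and $x'$. Then $\|\Phi_i\|\leq C\delta$ for $i\geq1$. Expressing $\xi_x,\xi_{x'}$ in terms of $\sigma_x,\sigma_{x'}$, we find
$$\sum_A\big(\bar\Phi(A^b)-\bar\Phi(A)\big)^2=2\|\Phi_2-\Phi_1\|^2\leq C\|\nabla_b\Phi\|^2+C\delta^2\eps^2|u(x_1')-u(x_1)|^2\,.$$
By \eqref{dens}, the event $\{\Phi>4\Psi\}$ has negligible probability. Hence $\|\nabla_b\Phi\|^2$ is at most $CE_{\tilde\nu}[\Phi\Psi(\nabla_bF)^2]$ plus a negligible term. Averaging over the outer configuration gives $E_\mu[\|\bar\Phi-\Phi^{\rm sym}\|^2]\leq C(r')^2\,\mf E(B_1)$, which proves \eqref{cb}.
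\end{proof}

We will sum \eqref{cb} over families of functions whose norms add up to at most $\mf g\,(r')^{d-1}$ within each cube $B_1$ of side $r'$. By Young's inequality, such a sum is bounded by
\begin{equation}\label{sum}
C\eps^{2\kappa}\mf E+CK^{d-1}\Big(\delta^2\eps^{3/2}+\eps^{-2\kappa}\mf g^2(r')^{d+1}+\mf g\,\delta\,r^d(r')^{-d/2}\Big)\,.
\end{equation}

\subsection{Proof of Proposition~\ref{key}}
Let $B$ be a cube of side $R$. Recall that $\eps R^{d/2}\leq\eps^{2d\kappa}$. By \eqref{dens} and Proposition~\ref{A1}(iii), the marginals of $\tilde\nu$, $\psi$ and $\mu$ on $5B$ have densities
\begin{equation}\label{near}
1+O(\eps^{2\kappa})\quad\text{in }L^q(\nu),\text{ for every }q<\infty\,.
\end{equation}
All functions below have $L^q(\nu)$ norms at most $C_q\eps^{-C}$. By interpolation, each of our bounds in $L^1$ or $L^2$ therefore holds for a slightly larger exponent, at the cost of an arbitrarily small power of $1/\eps$. We use this remark whenever we apply H\"older's inequality. In particular, for functions supported in $5B$, the bounds with $\prec$ pass from $\nu$ to $\tilde\nu$.

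Let $X_b=\sum_{j=1}^kX_b^j$ and $X_b^0=\mathbf 1_{\{b\in\mc M\}}$. Since $r_0\prec1$, the bounds \eqref{b2} hold also for $j=0$. Outside an event of negligible probability, $Z_b=\eps X_b$. Moreover,
$$\sum_bc_b^*X_b=\sum_y\tau_y\sum_j\big(L^*h_j+I_{\varphi_j}(W)\big)+\text{const}\,.$$
Expanding the exponential in \eqref{V} and using \eqref{lin}, we get
\begin{equation*}
V=\text{const}+\eps\sum_y\tau_yz+\eps^2\sum_bc_b^*\Big(\tfrac12X_b^2-X_b^0X_b\Big)+\sum_bY_b\,.
\end{equation*}
Here $Y_b$ is supported in $5B$ if $b$ lies over $B$, and it vanishes for $|x_1|>R$. Outside the exceptional event, $|Y_b|\leq C\eps^3(|X_b|^3+X_b^0X_b^2)$. Since $E_\psi[V]=0$, it suffices to estimate $E_\mu-E_\psi$ on each of the three sums. We say that a contribution is \textit{small} if it is $\prec\delta\eps^{2+\kappa/2}K^{d-1}$.

\smallskip
\textit{The first sum.} Apply Lemmas~\ref{cond} and~\ref{cov} to each $G=\eps\tau_yz$, with $r=R$ and $r'=\ell=\ell_2$. By \eqref{b1} we may take $\mf g\prec\eps R^{-d}$. Then
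\begin{gather*}
\mf g\,\theta_{\ell_2}\delta\ell_2^{d/2}\prec\delta\eps^{2+1/d-5d\kappa}\,,\qquad\eps^{-2\kappa}\mf g^2\ell_2^{d+1}\prec\eps^{4-2/d-10d\kappa}\,,\\
\mf g\,\delta R^d\ell_2^{-d/2}\prec\delta\eps^{2+\kappa/2}\,.
\end{gather*}
Because $4-2/d\geq10/3$, the errors of Lemma~\ref{cond} and the second term of \eqref{sum} are small.

\smallskip
\textit{The second sum.} It is a combination, with bounded coefficients, of the $\Theta$-invariant functions
$$G_{B_0}^{ij}=\eps^2\sum_{b\text{ over }B_0}c_b^*X_b^iX_b^j\,,\qquad0\leq i\leq j\leq k\,,$$
where $B_0$ runs over the cubes of side $r_j$. The function $G^{ij}_{B_0}$ is supported in $3B_0$, and only $Cr_ir_j^{d-1}$ bonds contribute to it. We claim that
\begin{equation}\label{G}
\|G^{ij}_{B_0}\|_1\prec\eps^2\,r_i^{1-d/2}r_j^{d/2-1}\,,\qquad\|G^{ij}_{B_0}\|\prec\eps^2\,r_j^{(d-1)/2}(r_i/r_j)^{1/2}\,.
\end{equation}
The first bound follows from the first estimate in \eqref{b2}. For the second, use the Cauchy--Schwarz inequality in $b$. By \eqref{b2}, the factor $(\sum_b|X_b^i|^2)^{1/2}$ is $\prec(r_j/r_i)^{(d-1)/2}r_i\leq r_j^{(d-1)/2}$ in every $L^q$. The factor $(\sum_b|X_b^j|^2)^{1/2}$, taken over the contributing bonds, is $\prec(r_i/r_j)^{1/2}$ in $L^2$.

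Fix $i$ and $j$. For each cube $B$ of side $\ell=\ell_1$, apply Lemma~\ref{cond} to $\sum_{B_0\subset B}G^{ij}_{B_0}$. The terms are finitely dependent under $\tilde\nu$, so the variance is $\prec\eps^4\ell_1^{d-1}$. The total error is thus $\prec\eps^{3-\kappa}\delta\ell_1^{d/2}K^{d-1}$, which is of order $\delta\eps^{2+(d-1)\kappa}K^{d-1}$ and hence small. We bound the covariances with $\Phi$ one cube $B_0$ at a time, in two cases.

If $r_i\geq\eps^{-\kappa}$, use \eqref{ca} and the first bound in \eqref{G}. The sum over $B_0$ is $\prec\delta\eps^2r_i^{1-d/2}K^{d-1}$, which is small.

If $r_i<\eps^{-\kappa}$, use \eqref{cb} with $r=r_j$ and $r'$ of order $\eps^{-\kappa}r_j$. Note that $r'\leq\ell_1$. By \eqref{G} we may take $\mf g\prec\eps^{2-\kappa/2}r_j^{-d/2}$. Then
$$\eps^{-2\kappa}\mf g^2(r')^{d+1}\prec\eps^{4-(d+4)\kappa}R\leq\eps^{4-2/d-d\kappa}\,,\qquad\mf g\,\delta\,r_j^d(r')^{-d/2}\prec\delta\eps^{2+(d-1)\kappa/2}\,,$$
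so the second term of \eqref{sum} is again small.

\smallskip
\textit{The third sum.} By \eqref{b2}, we have $E_\nu[|X_b^j|^3]\prec r_j^{1-d}$, and $X_b^j$ is nonzero for at most $Cr_jK^{d-1}$ bonds. Also $\|X_b\|\prec1$. Hence $\sum_b\|Y_b\|_1\prec\eps^3K^{d-1}$. By \eqref{near}, the contribution is $\prec\eps^{3+2\kappa}K^{d-1}$, which is small.

There are at most $CN^2$ families in all, and each contributes at most $C\eps^{2\kappa}\mf E$ plus a small term. This proves the proposition.\qed

\section{Characterization of the current}\label{s8}

We use the basic coupling, in which several copies of the process share the Poisson clocks of the directed bonds. Two copies which differ at one site keep differing at exactly one site. Hence, on the cylinder, changing one site of the initial configuration changes the net number of crossings of any layer by at most one.

\subsection{Proof of Proposition~\ref{P2}}
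We keep the setting of Section~\ref{s7}, with $\rho_\pm$ as in \eqref{rho}. Fix $n_0>\delta^{-2}$, and let $\mc B$ be the union of the layers $n_0\leq n<2n_0$. Let $\bar Q_t$ be $1/n_0$ times the net number of crossings of the bonds of $\mc B$ up to time $t$. Choose a sign and define
$$F_t(\eta)=\log\bb E_\eta\big[e^{\pm\delta\bar Q_t}\big]\,.$$
By the basic coupling, $F_t$ is admissible. Its dependence on distant sites decays exponentially, which justifies the computations below. Let $\mu$ and $\mf E$ be associated with $F=F_t$. Put $\delta_b=\pm\delta(\eta(x)-\eta(x'))/n_0$ for $b\in\mc B$, and $\delta_b=0$ otherwise. By the Feynman--Kac formula,
$$\frac d{dt}\log E_\psi\big[e^{2F_t}\big]=2\sum_bE_\mu\big[\alpha_bc_b\big(e^{\nabla_bF+\delta_b}-1\big)\big]\,.$$
For $|a|,|a'|\leq1$ we have
$$2(e^{a+a'}-1)\leq(e^{2a}-1)-(e^a-1)^2+2a'+C\big(|aa'|+|a'|^2\big)\,.$$
By \eqref{V}, the terms $e^{2\nabla_bF}-1$ add up to $E_\mu[V]$. Also, $E_\mu[c_b(\nabla_bF)^2]\geq C^{-1}E_\mu[(\nabla_bF)^2]$, because $c_b+c_b^*=2s_b$ and an exchange alters $\mu$ by a bounded factor. Therefore
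\begin{equation}\label{diff}
\frac d{dt}\log E_\psi\big[e^{2F_t}\big]\leq E_\mu[V]-\frac{\mf E}C\pm\frac{2\delta}{n_0}\sum_{b\in\mc B}E_\mu[j_b]+\frac{CK^{d-1}}{n_0}\,.
\end{equation}

Let us evaluate the currents. With $\xi_x=\eta(x)-\rho_+$ and $b\in\mc B$,
$$j_b=\mf j(\rho_+)+s(\xi_x-\xi_{x+e})+\frac m2(1-2\rho_+)(\xi_x+\xi_{x+e})-m\,\xi_x\xi_{x+e}\,.$$
In this region $\psi$ is a Bernoulli measure, so the conditional mean of $\xi_x$ under $\mu$, given all other sites, is $O(\delta)$. Thus the third term has mean $O(\eps\delta)$. The second term telescopes.

For the last term, let $n_1=\lceil\delta^{-2}\rceil$ and $\bar\xi=n_1^{-1}\sum_{i=1}^{n_1}\xi_{x+ie}$. The bound on conditional means gives $E_\mu[\bar\xi^2]\leq C\delta^2$, and then $|E_\mu[\xi_x\bar\xi]|\leq C\delta^2$. Replacing $\xi_{x+ie}$ by $\xi_{x+(i+1)e}$ in $E_\mu[\xi_x\xi_{x+ie}]$ amounts to one exchange along a bond $b'$, and costs at most $CE_\mu[|\nabla_{b'}F|]$. By the Cauchy--Schwarz inequality,
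$$\Big|\frac1{n_0K^{d-1}}\sum_{b\in\mc B}E_\mu[j_b]-\mf j(\rho_+)\Big|\leq C\eps\delta+\frac C{n_0}+Cn_1\Big(\frac{\mf E}{n_0K^{d-1}}\Big)^{1/2}\,.$$

We insert this bound and Proposition~\ref{key} into \eqref{diff}. All terms with $\mf E$ are absorbed by $-\mf E/C$. Since $F_0=0$, Jensen's inequality gives
$$\pm2\delta\,\bb E_\psi[\bar Q_t]\leq\log E_\psi\big[e^{2F_t}\big]\leq tK^{d-1}\Big(\pm2\delta\,\mf j(\rho_+)+C\delta\eps^{2+\kappa/4}+\frac{Cn_1^2}{n_0}\Big)\,.$$
Taking $n_0$ large in terms of $\eps$ only, and using both signs, we get
$$\big|K^{1-d}\,\bb E_\psi[\bar Q_t]-t\,\mf j(\rho_+)\big|\;\leq\;Ct\,\eps^{2+\kappa/4}\,.$$

The variable $\bar Q_t$ differs from the net number of crossings of $\mc M$ by at most $2n_0K^{d-1}$. The measures $\psi$ and $\nu_{\rho_-,\rho_+}$ can be coupled so as to agree outside $CRK^{d-1}$ sites. Consequently,
$$\big|\bb E_{\nu_{\rho_-,\rho_+}}[Q_t]-t\,\mf j(\rho_+)\big|\;\leq\;Ct\,\eps^{2+\kappa/4}+Cn_0$$
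on the cylinder, uniformly in $K$. For fixed $t$, the expectation converges as $K\to\infty$ to the one on $\bb Z^d$. Dividing by $t$ and letting $t\to\infty$ concludes the proof.\qed

\subsection{Proof of Proposition~\ref{P1}}\label{s82}
We couple three processes. The first two have generator $L_\alpha$. The process $\eta^1$ starts from an invariant measure with current $J(\alpha)$, and $\eta^2$ starts from $\nu_{\rho_-,\rho_+}$. The third one, $\eta^3$, has generator $L$ and starts from $\nu$. It uses additional clocks on $\mc M$. We choose a transversally invariant initial law with $\eta^3\leq\eta^2$ on $\{x_1\leq0\}$ and $\eta^3\geq\eta^2$ on $\{x_1\geq1\}$.

Let $J'$ be a limit point of $t^{-1}\bb E_{\nu_{\rho_-,\rho_+}}[Q_t]$. Let $\pi$ be a limit of the time averages of the joint law along the same times. Then $\pi$ is invariant, and $\eta^2$ has current $J'$ through every layer. So $J'\leq J(\alpha)$, and we must prove the opposite inequality.

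An $(i,i')$-\textit{discrepancy} is a site where $\eta^i=1$ and $\eta^{i'}=0$. Let $\mc J^{ii'}(n)$ be the mean net rate, under $\pi$, at which such discrepancies move across a bond of the layer $n$. Discrepancies between $\eta^1$ and $\eta^2$ can disappear but are never created. By stationarity, $\mc J^{21}(n)$ is therefore nonincreasing in $n$. Discrepancies between $\eta^2$ and $\eta^3$ are created only at the membrane. By the initial ordering,
\begin{equation}\label{sign}
\mc J^{32}(n)\leq0\ \text{ for }n<0\,,\qquad\mc J^{23}(n)\geq0\ \text{ for }n>0\,.
\end{equation}

Let $\pi_\pm$ be limit points of the Ces\`aro averages of $\pi$ seen from the sites $ne$, as $n\to\pm\infty$. These measures are translation invariant, and invariant for the coupled dynamics without membrane. By Theorem~\ref{A4}, the three configurations are pairwise ordered under $\pi_\pm$, and each is a mixture of Bernoulli measures. Denote their densities by $\varrho^1$, $\varrho^2$ and $\varrho^3=1/2$. By the ergodic theorem, the corresponding Ces\`aro limits of $\mc J^{ii'}(n)$ are
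$$\mc J^{ii'}_\pm=E_{\pi_\pm}\Big[\big(\mf j(\varrho^i)-\mf j(\varrho^{i'})\big)\,\mathbf 1_{\{\varrho^i>\varrho^{i'}\}}\Big]\,.$$
Since $\mf j$ has a strict maximum at $1/2$, the inequalities \eqref{sign} force $\varrho^2\geq1/2$ under $\pi_-$ and $\varrho^2\leq1/2$ under $\pi_+$. In turn, this gives $\mc J^{12}_-\leq0$ and $\mc J^{21}_+\geq0$. Therefore
$$J(\alpha)-J'=E_{\pi_-}\big[\mf j(\varrho^1)-\mf j(\varrho^2)\big]=\mc J^{12}_--\mc J^{21}_-\leq\mc J^{12}_--\mc J^{21}_+\leq0\,,$$
which finishes the proof.\qed

\appendix
\section{Auxiliary results}

\begin{proposition}[see \cite{blm}]\label{A1}
Let $2\leq q<\infty$.
\begin{enumerate}[(i)]
\item If $f\in L^2(\nu)$ has degree at most $n$, then $\|f\|_q\leq(q-1)^{n/2}\|f\|$.
\item If $H_1,\ldots,H_n$ are independent and centered, then $\|\sum_iH_i\|_q^2\leq C_q\sum_i\|H_i\|_q^2$.
\item Let $H$ be a function of independent variables, and suppose that changing the $i$-th one changes $H$ by at most $a_i$. Let $a^2=\sum_ia_i^2$. Then $E[e^{t(H-E[H])}]\leq e^{t^2a^2/8}$ for all real $t$. In particular, $\|e^{H-E[H]}-1\|_q\leq C_q\,a$ if $a\leq1$.
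\end{enumerate}
\end{proposition}

\begin{theorem}[Spectral gap of the symmetric exclusion, see \cite{ds,kl}]\label{A2}
Let $f$ be a function on the subsets of cardinality $n$ of a box whose sides are of order $r$, and let $\bar f$ be its average. Then, uniformly in $n$,
$$\sum_A\big(f(A)-\bar f\big)^2\leq Cr^2\sum_b\sum_A\big(f(A^b)-f(A)\big)^2\,,$$
where $b$ runs over the bonds of the box and $A^b$ is $A$ with the endpoints of $b$ exchanged.
\end{theorem}

\begin{theorem}[Dobrushin's comparison, see {\cite[Theorem 8.20]{ge}}]\label{A3}
Consider a positive probability measure for finite-valued spins on a finite graph of maximal degree $\Delta\geq1$. Suppose that the conditional law of each spin, given the others, depends only on its neighbors and varies with them by at most $\theta\leq1/(2\Delta)$ in total variation. Let $G$ depend on $n$ spins, all at graph distance at least $k$ from a set $\Gamma$. Then the conditional expectation of $G$ given the spins in $\Gamma$ has oscillation at most $4n\,2^{-k}\|G\|_\infty$.
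\end{theorem}

\begin{theorem}[{\cite[Section VIII.3]{li}}]\label{A4}
Let $\pi$ be a translation invariant probability measure which is invariant for the basic coupling of two processes with generator $L$. Then $\pi(\eta\leq\eta'\text{ or }\eta\geq\eta')=1$, and both marginals of $\pi$ are mixtures of the measures $\nu_\rho$.
\end{theorem}

\end{document}
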